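\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hc}{\overline{\mathbb C^+}}
\newcommand{\x}{\mathbf x}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The least singular value and singular vector delocalisation\\ in every stable domain of attraction}
\author{Claude}
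\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N\times N$ matrices with i.i.d.\ real entries in the domain of attraction of a stable law of any index $\alpha\in(0,2]$, centred if $\alpha=2$. We show that the least singular value, suitably normalised, has the Gaussian limit law. This removes the exceptional set of indices from a theorem of Louvaris, together with the assumptions that the entries are symmetric and close to an exactly stable law. It also reduces the moment assumption of Tao and Vu to a finite variance. For power-law tails we further show that the singular vectors at small energy have sup-norm $\mathcal O((\log N)^{1/\alpha}N^{-1/2})$. When $1\le\alpha<2$ this holds at all bounded energies. The proof derives the fixed point equation for the resolvent directly at the scale $(\log N)/N$, and does not need to invert its linearisation.
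\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The limit law of the least singular value of a square Gaussian matrix was found by Edelman \cite{Ed}. Tao and Vu \cite{TV} showed that it is shared by all matrices with centred i.i.d.\ entries having a finite moment of sufficiently high order. Che and Lopatto \cite{CL} extended this to sparse matrices by using Dyson Brownian motion. For light tails there are also sharper rates \cite{Wa} and precise lower tail asymptotics \cite{SSS,Hag}.

For entries with tail index $\alpha<2$, the limiting spectral measure was identified in \cite{BAG,BDG,BCC}. Bordenave and Guionnet \cite{BG1,BG2} proved local laws at intermediate scales for symmetric L\'evy matrices. Aggarwal, Lopatto and Yau \cite{ALY} then proved GOE statistics and complete delocalisation in two regimes: at nonzero energies for $1<\alpha<2$, and near zero for $\alpha$ outside a countable set $\mathcal A$. For $\alpha<1$, Aggarwal, Bordenave and Lopatto \cite{ABL} studied the mobility edge, with a notion of delocalisation in which $N\to\infty$ before the spectral parameter reaches the real axis. For rectangular L\'evy matrices, Han \cite{Han} determined the least singular value up to logarithmic factors.

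The closest work to ours is that of Louvaris \cite{Lou}. There the entries have the law of $Z+J$, where $Z$ is symmetric $\alpha$-stable and $J$ is independent, symmetric and of finite variance. For $\alpha\in(0,2)\setminus\mathcal A$, Theorem 1.2 of \cite{Lou} gives Edelman's law with a polynomial rate, and the bound $N^{\delta-1/2}$ on the singular vectors at small energy. The set $\mathcal A$ comes from \cite{BG2}, where it arises in inverting a linearised fixed point equation. It is not explicit, and by construction it contains $1/2$ and $1$. In particular Cauchy entries are excluded. Both \cite{ALY} and \cite{Lou} conjecture that no index is really exceptional.

We prove this conjecture for the model of \cite{Lou}, and we do so for all regularly varying tails, with no symmetry assumption. The argument includes the endpoint $\alpha=2$, where we know of no earlier proof under a second moment assumption alone. We also replace the factor $N^\delta$ by an explicit power of $\log N$. For $1\le\alpha<2$ we obtain delocalisation at all bounded energies, as predicted in \cite{TBT} for the symmetric model.

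Several ingredients come from earlier work. The fixed point equation is the bipartite form of the one in \cite{BCC}. The Gaussian linearisation of heavy-tailed quadratic forms, and the truncation of their off-diagonal part, come from \cite{BG1,BG2,ALY}. The overall plan is the three step strategy \cite{EY}, as in \cite{ALY,Lou}. Our derivation of the fixed point equation is modelled on Chatterjee's treatment of mean-field equations \cite{Ch}. The contraction argument at zero energy is in the spirit of Froese, Hasler and Spitzer \cite{FHS}. The reduction to a small matrix by projecting a few rows is due to Tao and Vu \cite{TV}.

\subsection{Main results}

\begin{defn}\label{def:model}
Let $\alpha\in(0,2]$ and $\beta=\alpha/2$. A real random variable $X$ has \emph{index $\alpha$} in the following cases.
\begin{itemize}
\item $\alpha<2$, and $\Pp(|X|>t)$ is regularly varying at infinity with exponent $-\alpha$. We then choose $a_N$ with $N\Pp(|X|>a_N)\to1$, and put $\kappa=\Gamma(1-\beta)$.
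\item $\alpha=2$, $X$ is centred and not identically zero, and $\E[X^2;|X|\le t]$ is slowly varying. We then choose $a_N\to\infty$ with $Na_N^{-2}\E[X^2;|X|\le a_N]\to1$, and put $\kappa=1$.
\end{itemize}
Let $D_N$ be the $N\times N$ matrix whose entries are independent copies of $X/a_N$.
\end{defn}

Write $\ell(u)=1-\E e^{-uX^2}$, and define
\begin{equation}\label{eq:constants}
\begin{gathered}
\xi=\Gamma\Big(1+\frac2\alpha\Big)\Big(\frac{\Gamma(1+\beta)}{\kappa}\Big)^{1/\alpha},\qquad
\psi_N=\frac{a_N}{a_{\lfloor N/\log N\rfloor}},\\
\Delta_N=\frac1N+\sup_{u\ge0}\frac{|N\ell(u/a_N^2)-\kappa u^\beta|}{1+u^2}.
\end{gathered}
\end{equation}
One always has $\Delta_N\to0$ and $\psi_N=(\log N)^{1/\alpha+o(1)}$; see Subsection \ref{sec:prelim}. Singular values are listed in increasing order, $s_1\le s_2\le\cdots$.

\begin{thm}\label{thm:main}
Let $X$ have index $\alpha\in(0,2]$.
\begin{enumerate}
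\item There are $c,C>0$ such that
\[
\sup_{r\ge0}\Big|\Pp\big(N\xi s_1(D_N)\le r\big)-\big(1-e^{-r^2/2-r}\big)\Big|\le C\Delta_N^c .
\]
\item There is $E_\alpha\in(0,\infty]$, depending only on $\alpha$, with $E_\alpha=\infty$ for $1\le\alpha<2$ and $E_2=2$, for which the following holds. For every $E<E_\alpha$ and $p>0$ there is $C$ such that, with probability at least $1-CN^{-p}$, every unit left or right singular vector $v$ of $D_N$ with singular value at most $E$ satisfies
\[
\|v\|_\infty\le C\psi_NN^{-1/2}.
\]
\end{enumerate}
\end{thm}

The first part extends to any fixed number of singular values. For an $n\times n$ matrix $A$, put $\Lambda_m(A)=(ns_1(A),\dots,ns_m(A))$. Let $L_n$ be the $n\times n$ matrix with i.i.d.\ centred Gaussian entries of variance $1/n$. The L\'evy distance $d(U,U')$ between the laws of two random vectors in $\R^m$ is the infimum of those $\delta>0$ for which
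\[
\Pp(U\le\mathbf r)\le\Pp(U'\le\mathbf r+\delta\mathbf 1)+\delta,\qquad
\Pp(U'\le\mathbf r)\le\Pp(U\le\mathbf r+\delta\mathbf 1)+\delta
\]
for all $\mathbf r\in\R^m$. Inequalities between vectors are coordinatewise.

\begin{thm}\label{thm:joint}
Let $X$ have index $\alpha\in(0,2]$ and fix $m\ge1$. There are $c,C>0$ such that
\[
d\big(\xi\Lambda_m(D_N),\Lambda_m(L_N)\big)\le C\Delta_N^c.
\]
\end{thm}

Both theorems are proved in Subsection \ref{sec:final}.

\begin{rem}
Suppose that $\alpha<2$ and $\Pp(|X|>t)=t^{-\alpha}(1+\mathcal O(t^{-\epsilon}))$ with $0<\epsilon<2-\alpha$, and take $a_N=N^{1/\alpha}$. Then
\[
\ell(u)=\int_0^\infty e^{-w}\,\Pp(X^2>w/u)\,dw=\kappa u^\beta+\mathcal O(u^{\beta+\epsilon/2}).
\]
Hence $\Delta_N=\mathcal O(N^{-c})$ and $\psi_N\sim(\log N)^{1/\alpha}$. The laws $Z+J$ of \cite{Lou} have such tails, by the tail expansion of $Z$ and Chebyshev's inequality for $J$. So Theorems 1.2 and 1.4 of \cite{Lou} hold for every $\alpha\in(0,2)$, with their polynomial rates.

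Our $\xi$ is the constant $\pi\rho_\alpha(0)$ used there, where $\rho_\alpha$ is the limiting symmetrised density. The closed formula for $\rho_\alpha(0)$ printed in \cite{Lou} has $\Gamma(1-\beta)$ and $\Gamma(1+\beta)$ interchanged. Solving the fixed point equation stated there gives \eqref{eq:constants}.
\end{rem}

\begin{rem}
For standard Cauchy entries, $a_N=2N/\pi$ and $\xi=1$. The least singular value $s$ of the unnormalised matrix therefore satisfies $\Pp(\pi s/2\le r)=1-e^{-r^2/2-r}+\mathcal O(N^{-c})$. For any centred $X$ of variance one, $a_N=\sqrt N$ and $\xi=1$, and Edelman's law holds with no further assumption.
\end{rem}

\begin{rem}
For $\alpha<1$ the number $E_\alpha$ comes from a compactness argument. We do not claim that it reaches the mobility edge.
\end{rem}

\section{Preliminaries and sketch of the proof}

\subsection{Preliminaries}\label{sec:prelim}

Throughout, $N$ is large. The constants $c,C>0$ may change from line to line, and may depend on $X$, on the sequence $(a_N)$ and on parameters declared fixed. We write $A\lesssim B$ for $A\le(\log N)^CB$. An event holds \emph{with overwhelming probability} if its complement has probability $\mathcal O(N^{-p})$ for every $p$. We put $\langle u\rangle=\max(-1,\min(u,1))$.

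We use the following standard consequences of Karamata's theorems \cite[Chapters 1 and 8]{BGT}. The function $\ell$ is regularly varying at $0$ with exponent $\beta$. The sequence $a_N$ is regularly varying with exponent $1/\alpha$. We have $\E|X|^q<\infty$ for $0<q<\alpha$, and
\begin{equation}\label{eq:karamata}
N\ell(u/a_N^2)\to\kappa u^\beta,\qquad \ell(t^{-2})\asymp t^{-2}\E[X^2;|X|\le t]\quad(t\to\infty).
\end{equation}
Since $\ell$ is increasing and concave, the first limit is locally uniform, $N\ell(u/a_N^2)\le C(1+u)$, and $a_N\ge c\sqrt N$. In particular $\Delta_N\to0$. Potter's bounds \cite[Theorem 1.5.6]{BGT} give $\psi_N=(\log N)^{1/\alpha+o(1)}$.

Multiplying $a_N$ by $\kappa^{1/\alpha}$ replaces $\kappa$ by $1$ in \eqref{eq:constants} and \eqref{eq:karamata}. This preserves $\xi D_N$ and $\psi_N$, and changes $\Delta_N$ by a bounded factor. \emph{From now on we assume that $\kappa=1$.}

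The comparison argument will require our estimates for small perturbations of the entries.

\begin{defn}
The law of a real random variable $x$ is \emph{admissible} if $x$ can be coupled with $x_0=X/a_N$ so that $\E|x-x_0|^2\le N^{-3/2}$. An \emph{admissible matrix} is an $N\times N$ matrix with i.i.d.\ entries of admissible law.
\end{defn}

All estimates below are uniform over admissible laws. Put $\ell_N(u)=1-\E e^{-ux^2}$ and $\omega(t)=N\ell(t^2/a_N^2)$. The function $\omega$ is increasing in $|t|$.

\begin{lem}\label{lem:adm}
There is $c_0\in(0,1/4]$ such that every admissible $x$ satisfies the following.
\begin{enumerate}
\item[(a)] $|N\ell_N(u)-u^\beta|\le C\Delta_N^{1/4}(1+u^2)$ for $u\ge0$.
\item[(b)] $N\E\min(x^2,1)\le C$, and $N\Pp(|x|>K)\le CK^{-\beta}$ for $K\ge1$.
\item[(c)] $|\E[x;|x|\le K]|\le CKN^{-1/2-c_0}$ for $K\ge1$.
\item[(d)] $N(1-|\E e^{itx}|)\ge c\,\omega(t)$ and $\omega(t)\ge c|t|^\beta$ for $1\le|t|\le N^{1/8}$.
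\end{enumerate}
\end{lem}

\begin{proof}
The map $x\mapsto(1-e^{-ux^2})^{1/2}$ is $\sqrt u$-Lipschitz. By Minkowski's inequality, the square roots of $N\ell_N(u)$ and $N\ell(u/a_N^2)$ differ by at most $\sqrt uN^{-1/4}$. This gives (a), and with $u=1$ the first part of (b). The second part follows from Potter's bounds and
\[
\Pp(|x|>K)\le2\ell(4K^{-2}a_N^{-2})+4K^{-2}N^{-3/2}.
\]

For (c), note that $\E[x;|x|\le K]=\E\langle x_0\rangle+\mathcal O(K/N+N^{-3/4})$. If $\alpha<2$, choose $q\in(\beta,\alpha)$ with $q\le1$. Then $|\E\langle x_0\rangle|\le\E|x_0|^q=N^{-q/\alpha+o(1)}$, and $q/\alpha>1/2$. If $\alpha=2$, centring gives $|\E\langle x_0\rangle|\le\E|x_0|^{3/2}\le CN^{-3/4}$.

For (d), let $X'$ be an independent copy of $X$. As $t\to\infty$, we have $(\E[X;|X|\le t])^2=o(\E[X^2;|X|\le t])$. This follows from centring if $\E X^2<\infty$, and otherwise from Cauchy--Schwarz on $\{|X|>t_0\}$ with $t_0$ large. Thus, for small $v>0$, \eqref{eq:karamata} gives
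\[
\Var(e^{ivX})=\E[1-\cos v(X-X')]\ge cv^2\,\E\big[(X-X')^2;|X|,|X'|\le1/v\big]\ge c\,\ell(v^2).
\]
Hence $N\Var(e^{itx_0})\ge c\,\omega(t)$, and $\omega(t)\ge c|t|^\beta$ by Potter's bounds. Replacing $x_0$ by $x$ changes $(N\Var(e^{itx_0}))^{1/2}$ by at most $|t|N^{-1/4}=o(1)$. Finally, $1-|\E e^{itx}|\ge\frac12\Var(e^{itx})$.
\end{proof}

Let $D$ be an $N\times N$ real matrix and let $\eta=\im z>0$. We set
\[
H=\begin{bmatrix}0&D\\D^T&0\end{bmatrix},\qquad R(z)=(H-z)^{-1}.
\]
The diagonal blocks of $R$ are $R^{[1]}=z(DD^T-z^2)^{-1}$ and $R^{[2]}=z(D^TD-z^2)^{-1}$. They have the same trace, and they are purely imaginary when $z$ is.

Let $\x^T$ be the first row of $D$, let $B$ consist of the other rows, and put $M=z(B^TB-z^2)^{-1}$. Thus $M$ is the block $R^{[2]}$ obtained when $\x$ is set to zero. The matrix $\im M$ is real and positive semidefinite, and $\|M\|\le1/\eta$. Schur's formula and the Ward identity give
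\begin{equation}\label{eq:schur}
R_{11}=-\frac1{z+\x^TM\x},\qquad \|M\|_{\HS}^2\le\frac{\im\tr M}{\eta}.
\end{equation}
We write $\E_\x$ and $\Pp_\x$ for integration over $\x$ with $B$ fixed. If $\tilde R$ is the resolvent after an arbitrary change of one row or one column of $D$, then $R-\tilde R$ has rank at most $2$ and norm at most $2/\eta$. Therefore
\begin{equation}\label{eq:rank}
\sum_{a=1}^{2N}|R_{aa}-\tilde R_{aa}|\le\frac4\eta,\qquad\text{and in particular}\qquad\sum_{j=1}^N|R^{[2]}_{jj}-M_{jj}|\le\frac4\eta.
\end{equation}

We quote two facts about Gaussian matrices, from \cite[Theorem 1.3]{TV} and \cite[Theorem 1.2]{Sz} respectively:
\begin{align}
&\sup_{r\ge0}\big|\Pp(ns_1(L_n)\le r)-(1-e^{-r^2/2-r})\big|\le Cn^{-c},\label{eq:edelman}\\
&\Pp(ns_l(L_n)>Cl)\le Ce^{-cl^2}\qquad(1\le l\le n/2).\label{eq:szarek}
\end{align}
Our own estimates also apply to $L_n$, with $\alpha=2$, $\xi=1$ and $\Delta_n=\mathcal O(1/n)$.

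\subsection{Sketch of the proof}

\begin{itemize}
\item \textbf{First step.} By \eqref{eq:schur}, all diagonal resolvent entries are controlled once a positive fraction of them have imaginary part of order one. We measure this fraction by a quantity $\Theta(z)$. For solutions of the limiting fixed point equation, $\Theta$ avoids a window $[2\theta,3\theta]$. Near zero energy, the reason is that the equation contracts the variance of $\re R_{aa}/\im R_{aa}$.

Suppose that the matrix put $\Theta(z)$ in this window with probability at least $N^{-p}$. We tilt its law to make this behaviour typical. By \eqref{eq:rank}, the tilt hardly changes the conditional law of a single row when $N\eta\gg\log N$. The fixed point equation therefore survives the tilt, which is a contradiction. Continuity in $z$ then keeps $\Theta$ above the window. This is Section \ref{sec:local}.

\item \textbf{Second step.} We add a Gaussian matrix whose entries have variance $k^4/N^2$, where $k$ is a small power of $N$. In the singular bases of the original matrix, the first $k$ rows of the sum are Gaussian up to a small error in total variation. The smallest singular values are then those of a $k\times k$ Gaussian matrix, up to a common random factor. The local law identifies this factor. This is Section \ref{sec:short}.

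\item \textbf{Third step.} We delete a very small proportion of the small entries of $D_N$, and restore the lost mean and variance by a Gaussian. A Lindeberg argument shows that the law of the smallest singular values barely changes. This is Section \ref{sec:comparison}.
\end{itemize}

\section{Local law at the optimal scale}\label{sec:local}

\subsection{Statement of the local law}

In this section $D$ is an admissible matrix. On the closed upper half plane $\Hc$, consider the bounded Lipschitz function $\chi(w)=\im w/(1+|w|^2)$. For probability measures $\mu_1,\mu_2$ on $\Hc$, put $\Theta(\mu_1,\mu_2)=\min(\mu_1(\chi),\mu_2(\chi))$. Define
\[
\mu_b^N=\frac1N\sum_{j=1}^N\delta_{R^{[b]}_{jj}(z)}\quad(b=1,2),\qquad\Theta(z)=\Theta(\mu_1^N,\mu_2^N).
\]

\begin{thm}\label{thm:bounds}
There is $E_\alpha$ as described in Theorem \ref{thm:main} with the following property. Fix $0<E<E_\alpha$, and let $\mathcal Z=\{z\in\Hc:|z|\le E\}\cup i[0,1]$. There is $\theta>0$, and for every $p>0$ there is $C_p$, such that with probability at least $1-N^{-p}$,
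\[
\Theta(z)\ge\theta\quad\text{and}\quad\max_a|R_{aa}(z)|\le\frac{C_p\psi_N^2}{\log N}\qquad\text{for all }z\in\mathcal Z\text{ with }\eta\ge\frac{C_p\log N}N.
\]
This remains true, uniformly in $u\in\R$, when the entry $D_{11}$ is replaced by $u$.
\end{thm}

On the imaginary axis we also need the value of the Stieltjes transform. Set
\[
\mathcal N_D(h)=\sum_{l=1}^N\frac{h^2}{(Ns_l(D))^2+h^2}=\frac hN\im\tr R^{[1]}(ih/N).
\]

\begin{thm}[Local law]\label{thm:local}
Fix $\epsilon>0$. For $N^\epsilon\le h\le N^{1/2}$,
\[
\Pp\big(|h^{-1}\mathcal N_D(h)-\xi|>C\Delta_N^c\big)\le C\Delta_N^c.
\]
\end{thm}

The proofs are in Subsections \ref{sec:pfbounds} and \ref{sec:pflocal}. We first record a consequence of Theorem \ref{thm:bounds}. Let
\[
\Upsilon=\max_a\big((|H|+N^{-1})^{-1}\big)_{aa}.
\]

\begin{cor}\label{cor:count}
The following hold with overwhelming probability.
\begin{enumerate}
\item[(a)] $\Upsilon\lesssim1$. This remains true, uniformly in $u$, when $D_{11}$ is replaced by $u$.
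\item[(b)] $Ns_l(D)\gtrsim l$ for $(\log N)^C\le l\le N$, and $Ns_l(D)\lesssim l$ for $1\le l\le N^{1/2}$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:bounds} for $(\log N)^2/N\le\eta\le1$, and recall that $\eta\im R_{aa}(i\eta)$ is increasing in $\eta$ and at most $1$. We obtain $\im R_{aa}(i\eta)\le L$ for all $a$ and all $\eta\ge1/N$, where $L\ge(\log N)^2$ is a fixed power of $\log N$. The spectral measure of $H$ at $e_a$ thus gives $[-\eta,\eta]$ mass at most $2L\eta$. Summing over dyadic $\eta$ proves (a).

For $h\ge1$ we have $\#\{l:Ns_l\le h\}\le2\mathcal N_D(h)\le2Lh$. Hence $Ns_l\ge l/(2L)$ for $l>2L$. Now let $2L<l\le N^{1/2}$ and $h=2l/\theta$. Since $\mathcal N_D(h)\ge h\Theta(ih/N)\ge\theta h$,
\[
2l\le\mathcal N_D(h)\le l+h^2\sum_{j>l}\min\big((Ns_l)^{-2},(2L/j)^2\big)\le l+\frac{CLh^2}{Ns_l}.
\]
So $Ns_l\le CLl$. Smaller $l$ follow by monotonicity.
\end{proof}

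\subsection{The fixed point equation}

Let $\mathcal P$ be the space of probability measures on $\Hc$ with finite first moment, equipped with the Wasserstein distance of order one. Let $W>0$ have Laplace transform $\E e^{-uW}=e^{-u^\beta}$. All negative moments of $W$ are finite.

If $\beta<1$, let $(\zeta_k)$ be a Poisson process on $(0,\infty)$ with intensity $\beta\,\Gamma(1-\beta)^{-1}u^{-1-\beta}du$. For i.i.d.\ $v_k\ge0$ independent of this process, Campbell's formula gives
\begin{equation}\label{eq:stable}
\sum_k\zeta_kv_k\overset d=(\E v_1^\beta)^{1/\beta}W.
\end{equation}
In this case $W$ has a continuous positive density $f_W$ on $(0,\infty)$, and $\sup_ttf_W(t)<\infty$. For a law $\nu$ on $\Hc$ with finite moment of order $\beta$, let $S_\nu=\sum_k\zeta_kw_k$, where the $w_k$ are i.i.d.\ with law $\nu$. If $\beta=1$, then $W=1$, and we let $S_\nu$ be the mean of $\nu\in\mathcal P$.

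By coupling and \eqref{eq:stable}, the law of $S_\nu$ is continuous in $\nu\in\mathcal P$. For $\beta<1$ it is also continuous along weakly convergent sequences with bounded moments of some order greater than $\beta$.

If $\nu(\chi)>0$, then $\im S_\nu>0$ almost surely. For $z\in\Hc$ we then let $\mathcal T_z\nu$ be the law of $-1/(z+S_\nu)$. It is weakly continuous in $(z,\nu)$ on $\{\nu(\chi)>0\}$.

\begin{defn}
A \emph{solution at $z\in\Hc$} is a pair $(\mu_1,\mu_2)\in\mathcal P^2$ with $\Theta(\mu_1,\mu_2)>0$ and
\[
\mu_1=\mathcal T_z\mu_2,\qquad\mu_2=\mathcal T_z\mu_1,\qquad\int w\,d\mu_1=\int w\,d\mu_2.
\]
It is \emph{imaginary} if both measures are supported on the imaginary axis.
\end{defn}

Given a solution, let $G_b$ have law $\mu_b$, and write $S_b=S_{\mu_b}$ and $\sigma_b=(\E(\im G_b)^\beta)^{1/\beta}$. Then $\im G_b>0$ almost surely, and $\im S_b$ has the law of $\sigma_bW$. Hence, for $q>0$,
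\begin{equation}\label{eq:solmom}
\E|G_1|^q\le C_q\sigma_2^{-q},\qquad\E|G_2|^q\le C_q\sigma_1^{-q}.
\end{equation}
Since $\chi(w)\le(\im w)^\beta$, a lower bound on $\Theta$ gives a lower bound on $\sigma_1$ and $\sigma_2$. By \eqref{eq:solmom} and the continuity of $\mathcal T$, for every $\theta>0$,
\begin{equation}\label{eq:compact}
\{(z,\mu_1,\mu_2):\ |z|\le1,\ (\mu_1,\mu_2)\text{ is a solution at }z,\ \Theta\ge\theta\}\quad\text{is compact.}
\end{equation}
Conversely, a lower bound on $\sigma_1$ and $\sigma_2$ gives a lower bound on $\Theta$. This follows from \eqref{eq:solmom} and
\[
\sigma_b^2\le(\E\im G_b)^2\le\E\chi(G_b)\;\E(1+|G_b|^2)^2.
\]

Part (b) of the next proposition is what removes the exceptional set.

\begin{prop}\label{prop:gap}
\begin{enumerate}
\item[(a)] Imaginary solutions at $z\in i[0,1]$ satisfy $\Theta\ge c(\alpha)>0$.
\item[(b)] If $\alpha<2$, every solution at $z=0$ is imaginary.
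\item[(c)] If $1\le\alpha<2$ and $0<r<E<\infty$, solutions with $r\le|z|\le E$ satisfy $\Theta\ge c(\alpha,r,E)>0$.
\item[(d)] If $\alpha=2$ and $E<2$, solutions with $|z|\le E$ satisfy $\Theta\ge c(E)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Here $G_1\overset d=i/(\eta+\sigma_2W)$ and $G_2\overset d=i/(\eta+\sigma_1W)$. Equality of the means forces $\sigma_1=\sigma_2=\sigma$. Then $\sigma^\beta\ge\E(1+\sigma W)^{-\beta}$, so $\sigma$ is bounded below.

\smallskip
(b) Let $\nu_b$ be the law of the slope $\re G_b/\im G_b$ under the probability measure biased by $(\im G_b)^\beta$. In the series defining $S_2$, map the marked point $(\zeta_k,w_k)$ to
\[
(\zeta_k\im w_k/\sigma_2,\ \re w_k/\im w_k).
\]
The image is a copy of $(\zeta_k)$ carrying independent marks $V_k$ of law $\nu_2$. Therefore
\[
S_2\overset d=\sigma_2W(\bar V+i),\qquad W=\sum_k\zeta_k,\qquad\bar V=\sum_k\pi_kV_k,\qquad\pi_k=\zeta_k/W,
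\]
and so
\[
G_1\overset d=\frac{i-\bar V}{\sigma_2W(1+\bar V^2)}.
\]
Let $\hat\E$ denote expectation biased by $W^{-\beta}$. Under $\hat\E$, the $V_k$ are still i.i.d.\ with law $\nu_2$ and independent of $(\pi_k)$. For $f\ge0$ we obtain
\begin{equation}\label{eq:slope}
\int f\,d\nu_1=\frac{\hat\E[f(-\bar V)(1+\bar V^2)^{-\beta}]}{\hat\E[(1+\bar V^2)^{-\beta}]}.
\end{equation}
The same holds with the indices exchanged.

We first check that $\nu_1$ and $\nu_2$ have all moments. By \eqref{eq:slope}, they have moments of order $2\beta$. Suppose they have moments of order $q>\beta$. Then $\hat\E|\bar V|^q<\infty$. For $q\ge1$ this is Jensen's inequality. For $q<1$ it follows from $|\bar V|^q\le\sum_k\pi_k^q|V_k|^q$ and Mecke's formula,
\[
\hat\E\sum_k\pi_k^q=C\int_0^\infty u^{q-1-\beta}\,\E(u+W)^{-q-\beta}\,du<\infty.
\]
Now \eqref{eq:slope} gives moments of order $q+2\beta$, and we iterate.

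The variables $\bar V^2$ and $(1+\bar V^2)^{-\beta}$ are negatively correlated, since the second is a decreasing function of the first. With $\lambda=\hat\E\sum_k\pi_k^2<1$, equation \eqref{eq:slope} therefore gives
\[
\int v^2\,d\nu_1\le\hat\E\bar V^2=\int v^2\,d\nu_2-(1-\lambda)\Var(\nu_2).
\]
Adding the inequality with the indices exchanged shows that both variances vanish. So $\nu_2=\delta_v$ and $\nu_1=\delta_{-v}$ for some $v\in\R$. Then $\E G_1=(i-v)\E\im G_1$ and $\E G_2=(i+v)\E\im G_2$. These are equal, so $v=0$.

\smallskip
(c) Suppose the claim fails. After exchanging indices if necessary, there is a sequence of solutions with $\sigma_1\le\sigma_2$, $\sigma_1\to0$ and $z\to z_\infty\ne0$.

For any $\nu$, \eqref{eq:stable} shows that $\re(\bar zS_\nu)/|z|$ has the law of $aW-a'W'$, where $a,a'\ge0$ and $W'$ is an independent copy of $W$. The density of $a'W'$ at $u>0$ is at most $C/u$, whatever the value of $a'>0$. Conditioning on $W$ and using $|z|\ge r$, we get
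\[
\Pp(|z+S_\nu|\le t)\le Ct/r\qquad(0<t\le r/2).
\]
Thus the $G_b$ have bounded moments of every order less than $1$. Along a subsequence, $G_b\Rightarrow G_b^\infty$ and $S_b\Rightarrow S_b^\infty$, and the limits satisfy the two distributional equations at $z_\infty$.

Since $\sigma_1\to0$, the variable $G_1^\infty$ is real. Hence $z_\infty$ and $G_2^\infty$ are real too. By the symmetry $(z,G_b)\mapsto(-\bar z,-\bar G_b)$, we may assume that $z_\infty>0$. Write $S_b^\infty\overset d=a_bW-a_b'W'$, where $a_b'>0$ exactly when $\Pp(G_b^\infty<0)>0$. As $W'$ can be arbitrarily small, $\Pp(z_\infty+S_1^\infty>0)>0$. So $G_2^\infty$ is negative with positive probability, and $a_2'>0$. The positivity of $f_W$ now shows that $Z=|z_\infty+S_2^\infty|$ satisfies $\Pp(Z<t)\ge ct$ for small $t$.

The first fixed point equation gives
\[
1\ge(\sigma_1/\sigma_2)^\beta\ge\E\big[(\im S_2/\sigma_2)^\beta\,|z+S_2|^{-\alpha}\big].
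\]
Pass to a joint limit in law. By Fatou's lemma, $\E[W^\beta Z^{-\alpha}]\le1$ for some coupling of $W$ and $Z$. On the other hand, since $\beta\ge1/2$, for $\epsilon\le1/2$ we have
\[
\Pp(W\le\epsilon)\le\inf_{u\ge1}e^{u\epsilon-\sqrt u}=e^{-1/(4\epsilon)}.
\]
For $\epsilon=1/(8|\log t|)$ the right side is $t^2$. So $\E[W^\beta;Z<t]\ge ct|\log t|^{-\beta}$ for $t\le t_0$, and
\[
\E[W^\beta Z^{-\alpha}]\ge\alpha\int_0^{t_0}t^{-\alpha-1}\E[W^\beta;Z<t]\,dt\ge c\int_0^{t_0}t^{-\alpha}|\log t|^{-\beta}\,dt.
\]
The last integral diverges for $\alpha>1$, and also for $\alpha=1$, where $\beta=1/2$. This is a contradiction.

\smallskip
(d) Both measures are the point mass at a root $w\in\C^+$ of $w^2+zw+1=0$. For $|z|\le E<2$, the roots are bounded and stay away from the real axis.
\end{proof}

\subsection{Bounds for quadratic forms}

\begin{lem}\label{lem:smallball}
Fix $\theta>0$, and suppose that $B$ satisfies $N^{-1}\sum_j\chi(M_{jj})\ge\theta$. For $1\le t\le N^{1/9}$ and $u>0$,
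\begin{equation}\label{eq:smallball}
\Pp_\x\big(|R_{11}|\ge t^2/u\big)\le e^{u/2}\big(e^{-c\,\omega(t)}+e^{-cN\eta}\big).
\end{equation}
This remains true if one coordinate of $\x$ is replaced by a constant. If $N\eta/\log N\to\infty$, then $\E_\x|R_{11}|^q\le C_q$ for every fixed $q>0$.
\end{lem}

\begin{proof}
Put $A=\im M$. Since $\chi(w)\le\min(1/2,\im w,1/\im w)$, at least $\theta N$ of the numbers $A_{jj}$ lie in $[\theta/2,2/\theta]$. Let $v=A^{1/2}g$, where $g$ is a standard Gaussian vector. Set
\[
\Phi=\frac1N\sum_j\big(1-\big||v_j|-2\big|\big)_+,
\]
where the sum runs over the random coordinates of $\x$. Then $\E\Phi\ge2c$. As a function of $g$, $\Phi$ is Lipschitz with constant $(\|A\|/N)^{1/2}\le(N\eta)^{-1/2}$. Gaussian concentration gives $\Pp(\Phi<c)\le e^{-c'N\eta}$.

Only indices with $1\le|v_j|\le3$ contribute to $\Phi$. Lemma \ref{lem:adm}(d) therefore gives
\[
\E_\x e^{-t^2\x^TA\x/2}=\E_g\prod_j\E_\x e^{itv_jx_j}\le\E_ge^{-c\,\omega(t)\Phi}\le e^{-c\,\omega(t)}+e^{-cN\eta}.
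\]
By \eqref{eq:schur}, $|R_{11}|\le1/(\x^TA\x)$, so Markov's inequality yields \eqref{eq:smallball}. For the moments, take $u=1$ and use $\omega(t)\ge ct^\beta$ together with $|R_{11}|\le1/\eta\le N$.
\end{proof}

The next lemma treats the off-diagonal part $U=\sum_{j\ne l}x_jx_lM_{jl}$. The entries need not be centred. What replaces centring is the observation that the mean of $\x$ is close to an average of rows of $B$.

\begin{lem}\label{lem:offdiag}
Suppose that $|z|\le C$ and $N\eta\ge\log N$. With overwhelming probability, $B$ satisfies
\[
\E_\x\min(|U|,1)\le C(N\eta)^{-c}\mathcal M,\qquad\text{where }\mathcal M=1+\frac1N\sum_j|M_{jj}|.
\]
\end{lem}

\begin{proof}
Let $K=(N\eta)^{c_0/2}$. Call a row \emph{bounded} if all its entries have modulus at most $K$. By Lemma \ref{lem:adm}, a row is bounded with probability at least $1-CK^{-\beta}$. Given this event its entries are i.i.d., with mean $\mu$ and variance $v$ satisfying
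\[
N\mu^2\le CK^2N^{-2c_0},\qquad v\le CK^2/N.
\]
Put $\mathbf m=\mu\mathbf 1\in\R^N$.

Let $I$ be the set of bounded rows of $B$. With overwhelming probability, $|I|\ge N/2$. Given $I$, the variables $Y_j=K^{-1}\sum_{i\in I}(B_{ij}-\mu)$ are independent. Each has bounded variance and is a sum of independent centred terms of modulus at most $2$. By Rosenthal's inequality all their moments are bounded, and a second application gives $\sum_jY_j^2\le CN$ with overwhelming probability. Taking $w=\mathbf 1_I/|I|$, we obtain
\[
\mathbf m=B^Tw+r,\qquad|w|^2\le2/N,\qquad|r|^2\le CK^2/N.
\]
The matrix $M$ is normal, with $|M|=|z|\,|B^TB-z^2|^{-1}$. Hence $\|B|M|B^T\|\le|z|+|z|^2/\eta\le C/\eta$, and
\begin{equation}\label{eq:mean}
|\mathbf m^TM\mathbf m|\le\mathbf m^T|M|\mathbf m\le\frac{CK^2}{N\eta},\qquad|M\mathbf m|^2\le\frac{\mathbf m^T|M|\mathbf m}\eta\le\frac{CK^2}{N\eta^2}.
\end{equation}

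Now condition on $\x$ being bounded, write $\x=\mathbf m+\bar\x$, and let $M^\circ$ be the off-diagonal part of $M$. By \eqref{eq:schur} and \eqref{eq:mean},
\begin{align*}
\E|\bar\x^TM^\circ\bar\x|^2&\le2v^2\|M\|_{\HS}^2\le CK^4\mathcal M/(N\eta),\\
\E|\mathbf m^TM^\circ\bar\x|^2&\le2v\big(|M\mathbf m|^2+\mu^2\|M\|_{\HS}^2\big)\le CK^4\mathcal M/(N\eta),\\
|\mathbf m^TM^\circ\mathbf m|&\le CK^2/(N\eta)+CK^2N^{-2c_0}\mathcal M.
\end{align*}
So the conditional mean of $|U|$ is at most $CK^2(N\eta)^{-2c_0}\mathcal M=C(N\eta)^{-c_0}\mathcal M$. Adding the probability $CK^{-\beta}$ that $\x$ is not bounded completes the proof.
\end{proof}

\begin{lem}\label{lem:diag}
Let $w_1,\dots,w_N\in\Hc$ be deterministic, depending on $N$, with $N^{-1}\sum_j\delta_{w_j}\to\nu$ in $\mathcal P$. Then $\sum_jx_j^2w_j\Rightarrow S_\nu$.
\end{lem}

\begin{proof}
If $|I|/N\to q$, Lemma \ref{lem:adm}(a) gives $\sum_{j\in I}x_j^2\Rightarrow q^{1/\beta}W$. By independence, this proves the claim when the $w_j$ lie in a fixed finite set. In general, choose a map $w\mapsto w'$ with finitely many values, whose level sets are $\nu$-continuity sets, such that $\int|w-w'|\,d\nu\le\epsilon$. Lemma \ref{lem:adm}(b) gives, for $K\ge1$,
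\[
\limsup_N\E\min\Big(1,\sum_jx_j^2|w_j-w_j'|\Big)\le CK^{-\beta}+CK^2\epsilon.
\]
Let $\epsilon\to0$ and then $K\to\infty$, using the continuity of $\nu\mapsto S_\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bounds}}\label{sec:pfbounds}

We first show that values of $\Theta$ which are impossible for solutions are very unlikely for the matrix.

\begin{prop}\label{prop:window}
Let $\mathcal K\subset\Hc$ be compact and let $\theta>0$. Suppose that no solution at a point of $\mathcal K$ has $\Theta\in[2\theta,3\theta]$. If $\mathcal K\subset i\R$, it suffices to assume this for imaginary solutions. Then for every $p>0$ there is $C_p$ such that
\[
\Pp\big(\Theta(z)\in[2\theta,3\theta]\big)\le N^{-p}
\]
whenever $N\ge C_p$, $z\in\mathcal K$ and $N\eta\ge C_p\log N$.
\end{prop}

\begin{proof}
Suppose not. Then for some $p$ there is a sequence $N\to\infty$, with admissible laws and points $z_N\to z\in\mathcal K$, along which $N\eta/\log N\to\infty$ and the probability exceeds $N^{-p}$. Here $\eta=\im z_N$.

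\emph{The tilt.} Let $\gamma=(N\eta\log N)^{1/2}$, so that $\log N\ll\gamma\ll N\eta$. Let $\mathfrak d$ be the distance from $\Theta(z_N)$ to $[2\theta,3\theta]$. Define a probability measure $\Q$ by
\[
\frac{d\Q}{d\Pp}=\frac{e^{-\gamma\mathfrak d}}{\E e^{-\gamma\mathfrak d}}\le N^pe^{-\gamma\mathfrak d}.
\]
It has the following properties.
\begin{enumerate}
\item[(i)] It is invariant under transposition and under permutations of the rows.
\item[(ii)] Every event of overwhelming $\Pp$-probability has overwhelming $\Q$-probability. So does $\{\mathfrak d\le\epsilon\}$ for each fixed $\epsilon>0$.
\item[(iii)] Under $\Q$, the conditional law of $\x$ given $B$ has density $1+o(1)$, uniformly, with respect to $\Pp_\x$.
\end{enumerate}
For (iii), note that by \eqref{eq:rank} a change of $\x$ changes $\gamma\mathfrak d$ by $\mathcal O(\gamma/(N\eta))$.

\emph{Tightness.} By (ii) and \eqref{eq:rank}, the hypothesis of Lemma \ref{lem:smallball} holds with overwhelming $\Q$-probability. That lemma, (iii) and the bound $|R_{11}|\le N$ give $\E_\Q|R_{11}|^2\le C$. By (i), $\E_\Q\int|w|^2d\mu_b^N\le C$ for $b=1,2$. So the laws of $(\mu_1^N,\mu_2^N)$ under $\Q$ are tight on $\mathcal P^2$.

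Pass to a subsequence converging in law to a random pair $(\mu_1,\mu_2)$. Almost surely, $\Theta(\mu_1,\mu_2)\in[2\theta,3\theta]$ and the two means are equal. If $\mathcal K\subset i\R$, both measures are supported on $i\R$.

\emph{The equation.} Let $f$ be bounded and Lipschitz on $\Hc$. Consider any deterministic sequence of matrices $B$ which satisfy the bound of Lemma \ref{lem:offdiag}, and for which $N^{-1}\sum_j\delta_{M_{jj}}\to\nu$ in $\mathcal P$ with $\nu(\chi)>0$. By \eqref{eq:schur} and Lemma \ref{lem:diag}, $\E_\x f(R_{11})\to(\mathcal T_z\nu)(f)$ along this sequence. Now (ii), \eqref{eq:rank} and the extended continuous mapping theorem show that, under $\Q$,
\[
\big(\mu_1^N,\mu_2^N,\E_\x f(R_{11})\big)\Rightarrow\big(\mu_1,\mu_2,(\mathcal T_z\mu_2)(f)\big).
\]

Let $F$ be bounded and Lipschitz on $\mathcal P^2$, and put $F_N=F(\mu_1^N,\mu_2^N)$. By \eqref{eq:rank}, $F_N$ is within $\mathcal O(1/(N\eta))$ of a function of $B$ alone. Using (i) and then (iii), we get
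\[
\E_\Q[\mu_1^N(f)F_N]=\E_\Q[f(R_{11})F_N]=\E_\Q[(\E_\x f(R_{11}))F_N]+o(1).
\]
In the limit,
\[
\E\big[\big(\mu_1(f)-(\mathcal T_z\mu_2)(f)\big)F(\mu_1,\mu_2)\big]=0.
\]
Since $F$ and $f$ are arbitrary, $\mu_1=\mathcal T_z\mu_2$ almost surely. By transposition, $\mu_2=\mathcal T_z\mu_1$. We have produced a solution excluded by the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
At $z=i$, formula \eqref{eq:schur} gives $(1+|\x|^2)^{-1}\le-iR_{11}\le1$. By Lemma \ref{lem:diag}, $|\x|^2\Rightarrow W$. Since the rows are independent, with overwhelming probability at least half of them have norm at most a constant depending only on $\alpha$. The same holds for the columns. Hence $\Theta(i)\ge\theta_0(\alpha)>0$ with overwhelming probability.

Suppose that $\alpha<2$. Choose $\theta$ so that $3\theta$ is smaller than both $\theta_0$ and the constant in Proposition \ref{prop:gap}(a). By Proposition \ref{prop:gap}(b), no solution at $0$ has $\Theta\in[2\theta,3\theta]$. By \eqref{eq:compact}, there is $r=r(\alpha)\in(0,1)$ such that this remains true for $|z|\le r$. So Proposition \ref{prop:window} applies to $\{|z|\le r\}$ and to $i[0,1]$.

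Let $\mathcal Z_N$ be the part of the union of these two sets where $N\eta\ge C_p\log N$. It is connected and contains $i$, and $\Theta$ is $CN^2$-Lipschitz on it. Take a union bound over an $N^{-3}$-net of $\mathcal Z_N$. For $C_p$ large, with probability at least $1-N^{-p-1}$, we have $\Theta(i)>3\theta$ and $\Theta$ never equals $5\theta/2$ on $\mathcal Z_N$. On this event $\Theta>2\theta$ throughout $\mathcal Z_N$.

For $\alpha<1$ we set $E_\alpha=r$. For $1\le\alpha<2$ and any $E\ge1$, repeat the argument on $\{r\le|z|\le E\}$, with a smaller $\theta$, using Proposition \ref{prop:gap}(c). For $\alpha=2$, run it on $\{|z|\le E\}$ with $1\le E<2$, using Proposition \ref{prop:gap}(d). This proves the bound on $\Theta$. By \eqref{eq:rank}, replacing $D_{11}$ changes $\Theta$ by $o(1)$.

Finally fix $z$ in the stated range. By \eqref{eq:rank}, the event above implies the hypothesis of Lemma \ref{lem:smallball} for every row and every column, whether or not $D_{11}$ has been replaced. Apply \eqref{eq:smallball} with $u=\log N$ and $t=K\psi_N$, where $K$ is a large constant. By \eqref{eq:karamata}, $\omega(t)\sim K^\alpha\log N$. The right side of \eqref{eq:smallball} is thus at most
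\[
N^{1/2}\big(N^{-cK^\alpha}+N^{-cC_p}\big).
\]
Take $K$ and $C_p$ large, and use a union bound over the indices and the net. The Lipschitz bound $|R_{aa}(z)-R_{aa}(z')|\le N^2|z-z'|$ extends the estimate to all $z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:pflocal}

Let $z=i\eta$ with $\eta=h/N$. Write $R^{[1]}_{jj}=ig_j$, $R^{[2]}_{jj}=ig_j'$ and $M=iA$, so that $1/g_1=\eta+\x^TA\x$. By Theorem \ref{thm:bounds} and Lemma \ref{lem:smallball}, all moments of $g_j$ and $g_j'$ are bounded. Put
\[
y=\max\Big(\theta,\frac1N\sum_jg_j^\beta\Big),\qquad y'=\max\Big(\theta,\frac1N\sum_j(g_j')^\beta\Big).
\]
With overwhelming probability both averages are at least $\theta$, since $\chi(ig)\le g^\beta$.

For $t>0$ we have the three estimates
\begin{align*}
\Big|\E_\x e^{-t/g_1}-\prod_j\big(1-\ell_N(tA_{jj})\big)\Big|&\le t\eta+(1+t)\E_\x\min(|U|,1),\\
\sum_j|\ell_N(tA_{jj})-\ell_N(tg_j')|&\le N\ell_N(4t/h),\\
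\Big|\prod_j\big(1-\ell_N(tg_j')\big)-\prod_je^{-(tg_j')^\beta/N}\Big|&\le\frac{C\Delta_N^{1/4}}N\sum_j\big(1+(tg_j')^2\big).
\end{align*}
The first comes from dropping $\eta$ and the off-diagonal part of $\x^TA\x$. The second uses \eqref{eq:rank} and the subadditivity and concavity of $\ell_N$. The third uses Lemma \ref{lem:adm}(a). Combining them with Lemmas \ref{lem:adm}(a) and \ref{lem:offdiag}, we obtain
\[
\E\big|\E_\x e^{-t/g_1}-e^{-t^\beta y'}\big|\le C\min\big(\Delta_N^c(1+t^2),\,t^{-2}\big).
\]
The second bound in the minimum follows from $\E g_1^2\le C$ and $y'\ge\theta$. For $q\in\{\beta,1\}$, integrate against $t^{q-1}dt/\Gamma(q)$. This gives
\begin{equation}\label{eq:condmom}
\E\big|\E_\x g_1^q-k_q(y')^{-q/\beta}\big|\le C\Delta_N^c,\qquad k_q=\frac{\Gamma(1+q/\beta)}{\Gamma(1+q)}.
\end{equation}

Let $F=N^{-1}\sum_jg_j^q-k_q(y')^{-q/\beta}$, and let $F_0$ be its value when $\x$ is set to zero. Then $F_0$ depends only on $B$, and $|F-F_0|\le Ch^{-\beta}$ by \eqref{eq:rank}. By the exchangeability of the rows and \eqref{eq:condmom},
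\begin{align*}
\E\min(F^2,1)\le\E[F\langle F\rangle]&=\E\big[\big(g_1^q-k_q(y')^{-q/\beta}\big)\langle F\rangle\big]\\
&=\E\big[\big(\E_\x g_1^q-k_q(y')^{-q/\beta}\big)\langle F_0\rangle\big]+\mathcal O(h^{-\beta})\le C\Delta_N^c.
\end{align*}
The same holds after transposition. Both $N^{-1}\sum_jg_j$ and $N^{-1}\sum_jg_j'$ equal $h^{-1}\mathcal N_D(h)$. Hence, with probability at least $1-C\Delta_N^c$, and up to errors $\mathcal O(\Delta_N^c)$,
\[
y=\frac{k_\beta}{y'},\qquad y'=\frac{k_\beta}y,\qquad h^{-1}\mathcal N_D(h)=k_1(y')^{-1/\beta}=k_1y^{-1/\beta}.
\]
The first two relations show that $y,y'\in[\theta,C]$. The third then gives $y=y'+\mathcal O(\Delta_N^c)$, and so $y=k_\beta^{1/2}+\mathcal O(\Delta_N^c)$. Since $k_1k_\beta^{-1/\alpha}=\xi$, the theorem follows. \qed

\section{Universality after a short time}\label{sec:short}

Fix $\epsilon\in(0,1/10)$, and put $k=\lfloor N^\epsilon\rfloor$ and $T=k^4$. The letter $g$ denotes a standard Gaussian variable independent of everything else.

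\begin{thm}\label{thm:short}
Let $y$ be a real random variable such that $y+\sqrt t\,g/N$ is admissible for every $t\in[0,T]$. Let $D'$ be the $N\times N$ matrix whose entries are independent copies of $y+\sqrt T\,g/N$. Then, for fixed $m$,
\[
d\big(\xi\Lambda_m(D'),\Lambda_m(L_k)\big)\le C\Delta_N^c.
\]
\end{thm}

Let $Y$ have i.i.d.\ entries with the law of $y$, and let $\Sigma=\diag(Ns_1(Y),\dots,Ns_N(Y))$. Let $\mathcal B(t)$ be a matrix of independent standard Brownian motions, independent of $Y$, and set $A(t)=\Sigma+\mathcal B(t)$. By orthogonal invariance, the singular values of $A(t)/N$ are distributed as those of an admissible matrix. For $t=T$ this matrix is $D'$.

In this section $B(t)$ denotes the last $N-k$ rows of $A(t)$. Almost surely it has full rank for all $t>0$, because the matrices of lower rank form a finite union of submanifolds of codimension at least two. Put
\[
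P_q(t)=\tr\big(B(t)B(t)^T\big)^{-q}.
\]
We first show that deleting $k$ rows removes the small singular values.

\begin{lem}\label{lem:flow}
With probability $1-\mathcal O(k^{-c})$, we have $P_2(T)\le k^{-3+1/50}$ and $P_1(T)\le k^{-1+1/100}$.
\end{lem}

\begin{proof}
Let $j=\lfloor k/10\rfloor$. Apply Corollary \ref{cor:count}(b) on a grid of times of mesh $N^{-4}$. With overwhelming probability, $A(t)$ moves by at most $1$ in norm between grid points. So there is a power $L\ge1$ of $\log N$ such that the stopping time
\[
\tau=\inf\Big\{t\ge0:\sum_{l>j}s_l(A(t))^{-2}\ge L/k\Big\}
\]
exceeds $T$ with overwhelming probability. The same corollary gives $P_2(0)=\sum_{l>k}\Sigma_{ll}^{-4}\lesssim k^{-3}$ with overwhelming probability. We condition on a matrix $Y$ with this last property.

By interlacing, $s_l(B(t))\ge s_l(A(t))$. Applying Cauchy--Schwarz to the first $j$ terms of $P_1$, we get
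\begin{equation}\label{eq:P1}
P_1\le\sqrt{jP_2}+L/k\qquad(t<\tau).
\end{equation}

The eigenvalues $\lambda_a$ of $BB^T$ have the Wishart generator \cite{Bru}
\[
\sum_a2\lambda_a\partial_a^2+\sum_a\Big(N+\sum_{b\ne a}\frac{\lambda_a+\lambda_b}{\lambda_a-\lambda_b}\Big)\partial_a.
\]
With $q_a=1/\lambda_a$, the drift of $P_2$ is therefore
\[
\mathcal D=(12-2N)P_3+2\sum_{a<b}(q_a+q_b)(q_a^2+q_aq_b+q_b^2)=4P_1P_2-2(k-3)P_3.
\]
As $P_2$ is a smooth function of $B$, this formula also holds at multiple eigenvalues.

Let $P_*=16L^2k^{-3}$ and $t<\tau$. If $P_2\le P_*$, then \eqref{eq:P1} gives $P_1\le4L/k$, and so $\mathcal D\le16LP_*/k$. If $P_2\ge P_*$, then \eqref{eq:P1} gives $P_1^2\le kP_2/3$. Since $P_2^2\le P_1P_3$, in this case
\[
\mathcal D\le\frac{P_2}{P_1}\big(4P_1^2-2(k-3)P_2\big)\le-\frac{kP_2^2}{2P_1}\le-\frac12P_2\sqrt{kP_2}\le-\frac{P_2}k.
\]
In both cases $\mathcal D\le(17LP_*-P_2)/k$. Hence $e^{t/k}(P_2(t)-17LP_*)$, stopped at $\tau\wedge T$, is a local supermartingale. It is bounded below, so it is a supermartingale, and
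\[
\E[P_2(T)\mathbf 1_{\tau>T}\mid Y]\le P_2(0)+17LP_*\lesssim k^{-3}.
\]
Markov's inequality gives the bound on $P_2(T)$, and \eqref{eq:P1} gives the bound on $P_1(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
We work at time $T$ and omit it from the notation. We discard finitely many events, each of probability $\mathcal O(\Delta_N^c)$.

\emph{Reduction to a $k\times k$ matrix.} By Corollary \ref{cor:count}(b), we may assume that $\sum_{l\le k}\Sigma_{ll}^2\lesssim k^3$. Given $Y$ and $B$, the first $k$ rows of $A$ have independent Gaussian entries of variance $T$. Removing their mean changes their law in total variation by at most $(\sum_{l\le k}\Sigma_{ll}^2/T)^{1/2}\lesssim k^{-1/2}$. After a coupling, we may thus assume that
\[
A=\begin{bmatrix}\sqrt T\,G\\B\end{bmatrix},
\]
where $G$ is a $k\times N$ standard Gaussian matrix independent of $B$.

Let $B^+=B^T(BB^T)^{-1}$, and let the columns of $V$ be an orthonormal basis of $\ker B$, chosen as a function of $B$. Since $V^TB^+=0$, the matrix $\Xi=GV$ is a $k\times k$ standard Gaussian matrix independent of $(B,GB^+)$. Put $\gamma_l=\sqrt k\,s_l(\Xi)$. Then $(\gamma_1,\dots,\gamma_m)$ has the law of $\Lambda_m(L_k)$. Direct multiplication shows that
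\[
A^{-1}=VZ+\begin{bmatrix}0&B^+\end{bmatrix},\qquad Z=\Xi^{-1}\begin{bmatrix}T^{-1/2}I&-GB^+\end{bmatrix}.
\]
The two summands have orthogonal ranges. So $(A^{-1})^TA^{-1}$ differs from $Z^TZ$ by a matrix of norm $\|B^+\|^2\le P_1$. Moreover,
\[
ZZ^T=(T^{-1}+P_1)\,\Xi^{-1}(\Xi^{-1})^T+\Xi^{-1}\mathcal E(\Xi^{-1})^T,\qquad\mathcal E=GB^+(GB^+)^T-P_1I.
\]
Given $B$ and $\Xi$, the entries of $\mathcal E$ are centred with variance at most $2P_2$, and the law of $\mathcal E$ is invariant under orthogonal conjugation. Using the singular value decomposition of $\Xi^{-1}$, we find
\[
\E\big[\|\Xi^{-1}\mathcal E(\Xi^{-1})^T\|_{\HS}^2\,\big|\,B,\Xi\big]\le2P_2\|\Xi^{-1}\|_{\HS}^4.
\]

By \eqref{eq:edelman}, we may assume that $\gamma_1\ge k^{-1/200}$. Corollary \ref{cor:count}(b) for $L_k$ then gives $\|\Xi^{-1}\|_{\HS}^2=k\sum_l\gamma_l^{-2}\le k^{1+1/50}$. By Lemma \ref{lem:flow} and Markov's inequality, we may assume that $\|\Xi^{-1}\mathcal E(\Xi^{-1})^T\|\le k^{-2/5}$. Weyl's inequality now yields
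\begin{equation}\label{eq:reduction}
\big|s_l(A)^{-2}-\rho^2\gamma_l^{-2}\big|\le2k^{-2/5}\quad(1\le l\le k),\qquad\rho^2=k(T^{-1}+P_1)\le2k^{1/100}.
\end{equation}

\emph{Identification of $\rho$.} Let $h=k^{1/20}$, and write $\mathcal N_*(u)=\sum_{l\le k}u^2/(\gamma_l^2+u^2)$. We compare $\mathcal N_{A/N}(h)$ with $\mathcal N_*(\rho h)$. For $l\le k^{1/5}$, use \eqref{eq:reduction} and the fact that $u\mapsto h^2u/(1+h^2u)$ is $h^2$-Lipschitz on $[0,\infty)$. For larger $l$, bound both sums by Corollary \ref{cor:count}(b). This gives
\[
|\mathcal N_{A/N}(h)-\mathcal N_*(\rho h)|\lesssim h^2(1+\rho^2)k^{-1/5}\le Ck^{-9/100}.
\]
By Theorem \ref{thm:local} for $D'$, it follows that $|\mathcal N_*(\rho h)-\xi h|\le\delta h$, where $\delta=C\Delta_N^{c_1}$ and $c_1\in(0,\epsilon)$ is small.

Apply Theorem \ref{thm:local} to $L_k$ at the two deterministic points $(\xi\pm3\delta)h$. If $c_1$ is small enough, then
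\[
\mathcal N_*((\xi-3\delta)h)<(\xi-\delta)h,\qquad\mathcal N_*((\xi+3\delta)h)>(\xi+\delta)h.
\]
Since $\mathcal N_*$ is increasing, $|\rho-\xi|\le3\delta$.

Inserting this into \eqref{eq:reduction} gives
\[
\Big|\Big(\frac{\gamma_l}{\xi s_l(A)}\Big)^2-1\Big|\le C\delta(1+\gamma_l^2).
\]
By \eqref{eq:szarek}, applied with $l$ of order $\delta^{-1/4}$, we may assume that $\gamma_m\le\delta^{-1/4}$. Then $|\xi s_l(A)-\gamma_l|\le C\delta^{1/4}$ for all $l\le m$. This proves the theorem.
\end{proof}

\section{Establishing universality and delocalisation}\label{sec:comparison}

\subsection{Green function comparison}

Take $\epsilon=c_0/100$ in the definition of $k$, where $c_0$ is given by Lemma \ref{lem:adm}. Put
\[
s=\frac{\sqrt T}N=\frac{k^2}N,\qquad\tau=N^{-c_0/3},\qquad\hat x=x_0\mathbf 1_{|x_0|\le\tau},
\]
where $x_0=X/a_N$. By \eqref{eq:karamata} and Lemma \ref{lem:adm}(b),(c),
\[
\E\hat x^2\ge c\tau^2\ell(\tau^{-2}a_N^{-2})\ge\frac{c\tau^2}N,\qquad
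|\E\hat x|\le CN^{-1/2-c_0}+\frac C{N\tau^2}\le CN^{-1/2-c_0}.
\]
In particular $s^2/\E\hat x^2<1$. Let $\varepsilon_*$ be an independent Bernoulli variable with mean $s^2/\E\hat x^2$, and define
\[
b=\E[\varepsilon_*\hat x],\qquad y=x_0-\varepsilon_*\hat x+b,\qquad x_1=y+sg.
\]
The bounds above give
\begin{equation}\label{eq:b}
|b|\le Cs^2\tau N^{1/2}.
\end{equation}
For $t\le T$ we have $\E|y+\sqrt t\,g/N-x_0|^2\le2s^2\le N^{-3/2}$. So $y$ satisfies the hypothesis of Theorem \ref{thm:short}. The matrix $D'$ of that theorem has entries distributed as $x_1$.

\begin{lem}\label{lem:match}
Let $\Phi:\R\to\R$ be bounded and $C^3$, with $|\Phi^{(q)}|\le K$ for $q=1,2,3$. Then
\[
|\E\Phi(x_1)-\E\Phi(x_0)|\le CK\tau s^2.
\]
\end{lem}

\begin{proof}
Let $y_0=x_0-\varepsilon_*\hat x$. Taylor's formula gives
\begin{align*}
\E\Phi(y_0)-\E\Phi(x_0)&=\E\big[\varepsilon_*(\Phi(0)-\Phi(\hat x))\big]=-b\Phi'(0)-\tfrac12s^2\Phi''(0)+\mathcal O(K\tau s^2),\\
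\E\Phi(x_1)-\E\Phi(y_0)&=b\,\E\Phi'(y_0)+\tfrac12s^2\,\E\Phi''(y_0)+\mathcal O\big(K(b^2+s^3)\big).
\end{align*}
For $q=1,2$, Lemma \ref{lem:adm}(b) gives
\[
|\E\Phi^{(q)}(y_0)-\Phi^{(q)}(0)|\le2K\,\E\min(|x_0|,1)\le CKN^{-1/2}.
\]
Add the two expansions and use \eqref{eq:b}.
\end{proof}

\begin{prop}\label{prop:compare}
For fixed $m$, we have $d(\Lambda_m(D_N),\Lambda_m(D'))\le C/k$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:count}(b), both vectors lie in $[0,k]^m$ with overwhelming probability. So it suffices to consider $\mathbf r\in[0,k]^m$. Choose smooth even functions $f_l$ with
\[
\mathbf 1_{[-r_l,r_l]}\le f_l\le\mathbf 1_{[-r_l-1/k,\,r_l+1/k]},\qquad|f_l^{(q)}|\le C_qk^q.
\]
Let $\varphi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Define
\[
F(D)=\prod_{l=1}^m\varphi\big(\tfrac12\tr f_l(NH)-l\big).
\]
The eigenvalues of $H$ are $\pm s_j(D)$, so
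\[
\mathbf 1\{\Lambda_m(D)\le\mathbf r\}\le F(D)\le\mathbf 1\{\Lambda_m(D)\le\mathbf r+k^{-1}\mathbf 1\}.
\]
It remains to show that $|\E F(D_N)-\E F(D')|\le C/k$.

We first bound the derivatives of $F$. Let $\partial$ denote differentiation in $D_{11}$, and put $\mathcal V=\partial H$, a matrix with two nonzero entries. Let $|\re w|\le k+1$ and $0<|\im w|\le1$. For real $\lambda$ we have $|\lambda-w|\ge c(|\lambda|+1)|\im w|/k$. The spectral theorem, Cauchy--Schwarz and the Ward identity then show that $R=(H-w/N)^{-1}$ satisfies
\[
\max_{a,a'}|R_{aa'}|\le\frac{Ck\Upsilon}{|\im w|},\qquad\max_{a,a'}|(R^2)_{aa'}|\le\frac{CNk\Upsilon}{|\im w|^2}.
\]
Consequently, for $q=1,2,3$,
\[
\big|\partial^q\tr(NH-w)^{-1}\big|=\frac{q!}N\big|\tr\big((R\mathcal V)^qR\big)\big|\le\frac{C(k\Upsilon)^q}{|\im w|^4}.
\]
Let $\tilde f_l$ be the almost analytic extension of $f_l$ of order four, cut off to $|\im w|\le1$. It satisfies $|\partial_{\bar w}\tilde f_l|\le Ck^5|\im w|^4$, and its support has area $\mathcal O(k)$. The Helffer--Sj\"ostrand formula
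\[
f_l(NH)=\frac1\pi\int_\C\partial_{\bar w}\tilde f_l(w)\,(NH-w)^{-1}\,d^2w
\]
gives $|\partial^q\tr f_l(NH)|\le Ck^{6+q}\Upsilon^q$. Hence
\begin{equation}\label{eq:Fder}
|\partial^qF|\le Ck^{21}(1+\Upsilon)^3\qquad(q=1,2,3).
\end{equation}

For $\vartheta\in[0,1]$, let $D^\vartheta$ have i.i.d.\ entries, each a copy of $x_1$ with probability $\vartheta$ and a copy of $x_0$ otherwise. This matrix is admissible. Let $\Phi_\vartheta(u)$ be the expectation of $F(D^\vartheta)$ when its $(1,1)$ entry is replaced by $u$. Use \eqref{eq:Fder}, Corollary \ref{cor:count}(a) and the deterministic bound $\Upsilon\le N$. They give $|\Phi_\vartheta^{(q)}(u)|\le k^{22}$ for all $u\in\R$ and $q=1,2,3$.

The function $F$ is invariant under permutations of rows and of columns. So, by Lemma \ref{lem:match},
\[
\Big|\frac d{d\vartheta}\E F(D^\vartheta)\Big|=N^2\big|\E\Phi_\vartheta(x_1)-\E\Phi_\vartheta(x_0)\big|\le CN^2k^{22}\tau s^2=Ck^{26}\tau\le\frac Ck.
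\]
Integrating over $\vartheta$ completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:joint}}\label{sec:final}

\begin{itemize}
\item Proposition \ref{prop:compare} and Theorem \ref{thm:short} give
\begin{equation}\label{eq:final}
d\big(\xi\Lambda_m(D_N),\Lambda_m(L_k)\big)\le C\Delta_N^c.
\end{equation}
For Gaussian entries, Lemma \ref{lem:adm} holds with any $c_0\le1/4$. So the same argument, with the same $k$, gives $d(\Lambda_m(L_N),\Lambda_m(L_k))\le CN^{-c}$. The triangle inequality proves Theorem \ref{thm:joint}.

\item The first part of Theorem \ref{thm:main} follows from \eqref{eq:final} with $m=1$ and from \eqref{eq:edelman}, because the limiting distribution function is Lipschitz.

\item For the second part, choose $E'\in(E,E_\alpha)$ and work on the event of Theorem \ref{thm:bounds} for $E'$. Let $v$ be a unit eigenvector of $D_ND_N^T$ with eigenvalue $\lambda^2$, where $0\le\lambda\le E$. Put $z=\lambda+i\eta$ with $\eta=C_p(\log N)/N$. Since
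\[
\im\frac z{\lambda^2-z^2}=\frac12\im\Big(\frac1{\lambda-z}+\frac1{-\lambda-z}\Big)\ge\frac1{2\eta},
\]
the spectral theorem gives, for every $j$,
\[
v_j^2\le2\eta\im R^{[1]}_{jj}(z)\le\frac{2C_p^2\psi_N^2}N.
\]
Eigenvectors of $D_N^TD_N$ are treated in the same way, using $R^{[2]}$. \qed
\end{itemize}

\end{document}
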